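\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ind}{\mathcal{I}}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{defn}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\usepackage{hyperref}
\usepackage[british]{babel}

\title{Closed Anosov extensions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the compact Riemannian manifolds with convex boundary that embed isometrically in a closed manifold of the same dimension whose geodesic flow is Anosov. There is no restriction on the dimension or on the topology. Chen, Erchenko and Gogolev had treated surfaces, balls and solid tori, and Guedes Bonthonneau oriented 3-manifolds. The main step is to close up any asymptotically hyperbolic manifold with a piece whose curvature is arbitrarily close to $-1$. Convexity turns out to be superfluous for surfaces, but it cannot be weakened to 2-convexity in higher dimension.
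\end{abstract}

\maketitle

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq 2$, with non-empty smooth boundary. A \emph{geodesic of $M$} is a unit speed solution of the geodesic equation that lies in $M$; it may touch $\partial M$ or run along it. The \emph{trapped set} consists of the vectors tangent to the geodesics of $M$ that are defined on all of $\R$. The following question was studied in \cite{CEG} and \cite{GB}.

\begin{problem}\label{prob}
When is $M$ isometric to a domain in a closed Riemannian $n$-manifold $N$ with Anosov geodesic flow?
\end{problem}

The trapped set has to be hyperbolic. By Klingenberg's theorem \cite{Kli}, $N$ has no conjugate points, so there can be none in $M$, nor in a small enlargement of $M$. To express the last requirement inside $M$, we need one more notion.

\begin{defn}
We say that $M$ has a \emph{conjugate point at infinity} if, along some geodesic ray $[0,\infty)\to M$, there is a nonzero bounded Jacobi field that vanishes at time $0$.
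\end{defn}

Here is what was known.

\begin{theorem}[\cite{CEG}, \cite{GB}]\label{thm:known}
Assume that $\partial M$ is strictly convex, that the trapped set is hyperbolic, and that a small enlargement of $M$ has no conjugate points. Then $N$ exists if the components of $\partial M$ are spheres, or if $M$ is an oriented 3-manifold.
\end{theorem}

Chen, Erchenko and Gogolev also indicate how to treat $\partial M\simeq\Ss^1\times\Ss^{n-2}$. By \cite[Theorem 3]{GB}, in dimension $n\geq4$ these results only cover balls and neighbourhoods of one closed geodesic, and the general case is left open there. Our main result settles it, and relaxes the convexity.

\begin{theorem}\label{thm:main}
Assume that $n=2$, or that $\II_{\partial M}\geq 0$. The following are equivalent.
\begin{enumerate}[(i)]
\item $M$ embeds isometrically in a closed $n$-manifold $N$ with Anosov geodesic flow.
\item The trapped set is hyperbolic, and $M$ lies in the interior of a (possibly incomplete) Riemannian $n$-manifold without conjugate points.
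\item The trapped set is hyperbolic, and $M$ has no conjugate points, finite or at infinity.
\end{enumerate}
In that case, for $\epsilon>0$ and all large $\kappa$, one can choose $N$ so that its sectional curvature is within $\epsilon\kappa^2$ of $-\kappa^2$ outside the $1/\kappa$-neighbourhood of $M$.
\end{theorem}

The piece $N\setminus M$ comes from a statement that involves no dynamics. A metric is \emph{$\epsilon$-pinched} if its sectional curvature $K$ satisfies $|K+1|\leq\epsilon$. A manifold $W$ is \emph{asymptotically hyperbolic} if it is the interior of a compact manifold $\overline W$ and its metric is $y^{-2}\bar g$, where $\bar g$ is a smooth metric on $\overline W$, $y$ is a boundary defining function, and $|dy|_{\bar g}=1$ on the boundary. The curvature then tends to $-1$ at infinity.

\begin{theorem}\label{thm:closing}
Let $W$ be an asymptotically hyperbolic $n$-manifold, $\epsilon>0$, and $W_0\subset W$ a compact set outside of which $W$ is $\epsilon$-pinched. Then a neighbourhood of $W_0$ embeds isometrically in a closed $n$-manifold that is $\epsilon$-pinched outside $W_0$.
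\end{theorem}

\begin{cor}\label{cor:negative}
A compact negatively curved manifold with convex boundary embeds isometrically in a closed negatively curved manifold of the same dimension. For every $\epsilon>0$, a compact domain in a convex co-compact hyperbolic manifold embeds isometrically in a closed $\epsilon$-pinched manifold of the same dimension.
\end{cor}

In Theorem \ref{thm:known}, the curvature of $N$ is constant beyond a collar of $M$. This is impossible in general. Take a closed complex hyperbolic surface $S$, scaled so that $K\leq-1$, and $M=S\times[-1,1]$ with the metric $dt^2+\cosh^2t\,g_S$. Since the Pontryagin number of $S$ is nonzero, no neighbourhood of a parallel copy of $\partial M$ carries a metric of constant curvature.

Our last statement shows that the assumptions of Theorem \ref{thm:main} are needed.

\begin{theorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
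\item For $n\geq2$, there is a metric on $\Ss^1\times D^{n-1}$ with strictly convex boundary, hyperbolic trapped set and no conjugate points, which has a conjugate point at infinity.
\item For $n\geq3$, there is a metric on $D^n$ that satisfies (ii) but not (i), although the sum of any two principal curvatures of the boundary is positive.
\end{enumerate}
\end{theorem}

The first example explains our wording of Theorem \ref{thm:known}. In \cite{CEG} and \cite{GB}, conjugate points are only excluded in $M$, and the enlargement is supplied by \cite[Lemma 2.3]{Gui}. That lemma uses the transversality of the stable and vertical bundles. This is automatic at interior points (Lemma \ref{lemma:infinity}), but the example shows that at boundary points it has to be assumed. The issue is a borderline one: under the assumptions of \cite{GB}, (ii) holds once an arbitrarily thin collar is removed from $M$.

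\textbf{Structure of the arguments.} As in \cite{CEG} and \cite{GB}, we first extend the metric through a thin collar, beyond which the curvature is very negative. Up to scale, the result is asymptotically hyperbolic. (For negatively curved $M$, see also \cite{WZ}.)

To close it up, we attach handles $B^k\times\Hh^{n-k}$ at infinity, for $k=0,\dots,n$. The core $B^k$ is a compact hyperbolic manifold with a long concave collar. The difficulty is to choose the cores so that no boundary remains after the last step. We read them off a smooth version of the strict hyperbolization of Charney and Davis \cite{CD}.

The closest earlier work is Ontaneda's Riemannian hyperbolization \cite{Ont}. Its version with a cone point \cite[\S11]{Ont} produces pinched pieces of the kind we need, under the assumption that the Whitehead group of the cross-section vanishes when the cross-section has dimension greater than $4$. Nguyen Phan \cite{NP} used it to realise nonpositively curved manifolds as totally geodesic hypersurfaces. We do not use Ontaneda's theorem. Attaching the handles one dimension at a time avoids his normal smooth structures, and with them the assumption on the Whitehead group.

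Finally, we obtain the Anosov property from a lower bound on the index form, in the spirit of \cite{AMB}. This replaces the analysis of Jacobi fields in \cite{CEG}, and does not require strict convexity.

\textbf{Organization of the paper.} Section \ref{sec:metric} contains the three local constructions of metrics. In Section \ref{sec:topology} we find the cores and prove Theorem \ref{thm:closing}. Theorem \ref{thm:main} and Corollary \ref{cor:negative} are proved in Section \ref{sec:flow}, and Theorem \ref{thm:examples} in Section \ref{sec:examples}. The letter $C$ denotes positive constants that may change from line to line.

\section{The constructions of metrics}\label{sec:metric}

\subsection{Extension through a thin collar}

This is a variant of the construction in \cite[\S1]{GB}. Let $\hat M=M\cup(\partial M\times[0,\infty))$. Extend $g$ smoothly to $\hat g=dt^2+g_t$ on the cylinder, with $g_t$ independent of $t$ for $t\geq1$. Thus $t$ is the signed distance to $\partial M$. We write $\II=\frac12\partial_tg_t$ and $M_a=M\cup\{0\leq t\leq a\}$.

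Fix a smooth nondecreasing function $p_1$, equal to $0$ for $t\leq0$, to $e^{-1/t}$ for small $t>0$, and to $1$ for $t\geq1$. For large $\kappa$, set
\[
p(t)=\kappa p_1(\kappa t),\qquad f(t)=\exp\int_0^tp,\qquad g_\kappa=dt^2+f^2g_t,
\]
with $p=0$, $f=1$ and $g_\kappa=g$ on $M$. Put
\[
P=\tfrac12p^2\quad\text{if }n\geq3,\qquad P=\tfrac12(p'+p^2)\quad\text{if }n=2.
\]
Then $P=\kappa^2/2$ for $t\geq1/\kappa$. Since $p_1\leq C(p_1'+p_1^2)$, we also have
\begin{equation}\label{eq:dim2}
p\leq CP/\kappa\qquad\text{if }n=2.
\end{equation}
The map $a\partial_t+X\mapsto a\partial_t+fX$, for $X$ tangent to the slices, is a linear isometry from $g_\kappa$ to $\hat g$. Let $\hat\Pi$ be the image of a plane $\Pi$ under this map.

\begin{lemma}\label{lemma:collar}
Assume that $n=2$ or $\II_{\partial M}\geq0$. The metric $\kappa^2g_\kappa$ is asymptotically hyperbolic. As $\kappa\to\infty$, the curvature $K_\kappa$ of $g_\kappa$ is $-\kappa^2+O(\kappa)$ on $\{t\geq1/\kappa\}$, and everywhere
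\[
K_\kappa(\Pi)\leq\hat K(\hat\Pi)-P+C\kappa^{-2}.
\]
\end{lemma}

\begin{proof}
For $t\geq1$, put $y=e^{-\kappa t}$. Then $\kappa^2g_\kappa=y^{-2}(dy^2+h)$, where $h$ is a constant multiple of $g_1$.

Choose a $\hat g$-orthonormal basis $\cos\vartheta\,X+\sin\vartheta\,\partial_t$, $Y$ of $\hat\Pi$, with $X,Y$ orthonormal and tangent to the slice. If $n=2$, then $\cos\vartheta=0$ and $X$ is absent. Passing from $\hat g$ to $g_\kappa$ adds $p\,\mathrm{Id}$ to the shape operator of the slices. Let $K^{int}$ be the curvature of $g_t$. The Riccati, Gauss and Codazzi equations give
\begin{align*}
K_\kappa(\Pi)-\hat K(\hat\Pi)={}&-p^2-\sin^2\vartheta\,\big(p'+2p\,\II(Y,Y)\big)\\
&-\cos^2\vartheta\;p\,\big(\II(X,X)+\II(Y,Y)\big)\\
&+(f^{-2}-1)\cos^2\vartheta\,K^{int}(X,Y)\\
&+(f^{-1}-1)\sin2\vartheta\,\langle\hat R(X,Y)Y,\partial_t\rangle.
\end{align*}
For $t\geq1/\kappa$ this is $-\kappa^2+O(\kappa)$. For $0\leq t\leq1/\kappa$ we have $\log f\leq p/\kappa$, so the last two lines are $O(p/\kappa)$. If $n\geq3$, then $\II\geq-C/\kappa$ in this region, and the sum is at most $-p^2+Cp/\kappa\leq-P+C\kappa^{-2}$. If $n=2$, it is at most $-2P+Cp$, and we use \eqref{eq:dim2}.
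\end{proof}

\subsection{Interpolation between two ends}

Until the end of Section \ref{sec:topology}, our manifolds depend on an integer $m\to\infty$, which we usually omit. Finitely many values of $m$ are discarded whenever needed. \emph{Numerical parameters without an index $m$ do not depend on $m$.}

The closed manifolds we consider come with reference metrics of \emph{bounded geometry}: the injectivity radius is bounded below, and the curvature and each of its covariant derivatives are bounded, independently of $m$. A tensor is \emph{uniform} if it is bounded independently of $m$, as is each of its derivatives. A map is uniform if its differential is. For metrics, diffeomorphisms and systems of coordinates, we ask the same of the inverse. Uniformity is preserved under composition, patching with uniform cutoffs, flowing for a bounded time, and passing to a level set of a uniform function whose gradient is bounded below.

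An \emph{end} over a closed manifold $Q$ is a metric $y^{-2}\bar g$ on $Q\times(0,y_0]$, where $\bar g$ is a uniform metric on $Q\times[0,y_0]$ that has the form $dy^2+h$ along $\{y=0\}$. If we only know that $|dy|_{\bar g}=1$ along $\{y=0\}$, we obtain this form by following the gradient lines of $y$. In particular, an asymptotically hyperbolic manifold has an end over its boundary.

The next lemma is a form of the warping trick of Farrell and Jones \cite{FJ}.

\begin{lemma}\label{lemma:interpolation}
Let $g_0,g_1$ be two ends over $Q$, and $\epsilon>0$. For all small $\tau>0$, there is an end that equals $g_0$ for $y\geq\tau$, equals $g_1$ for $y\leq\tau^2$, and is $\epsilon$-pinched for $y\leq3\tau$.
\end{lemma}

\begin{proof}
Take $(1-\theta)g_0+\theta g_1$, where $\theta=\theta_0(\log y/\log\tau)$, and $\theta_0:\R\to[0,1]$ equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Fix a point $(q,y_*)$ with $y_*\leq3\tau$, and normal coordinates $x$ on $Q$ at $q$. Write $(x,y)=y_*(x',y')$, with $|x'|\leq1$ and $1/2\leq y'\leq2$. In these coordinates and in $C^2$ norm, $g_i$ is within $O(\tau)$ of $(dy'^2+h_i(q))/y'^2$, and $\theta$ is within $O(1/|\log\tau|)$ of a constant. So our metric is $C^2$ close to $(dy'^2+h_*)/y'^2$, where $h_*$ is a constant inner product lying in a fixed compact set. The latter metric has curvature $-1$.
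\end{proof}

\subsection{Handles with a hyperbolic core}

Fix $\epsilon>0$, and $W_0$ as in Theorem \ref{thm:closing}. We say that a closed $(n-1)$-manifold $Q$ is \emph{reached} if, for large $m$, there is a Riemannian $n$-manifold without boundary such that
\begin{itemize}
\item it is the union of a compact set and of an end over $Q$;
\item it contains a neighbourhood of $W_0$ isometrically, away from the end;
\item it is $\epsilon$-pinched outside $W_0$.
\end{itemize}
Thus $\partial\overline W$ is reached, and Theorem \ref{thm:closing} says that the empty manifold is reached.

Let $0\leq k\leq n$ and $\delta>0$, and let $\Sigma$ be a closed $(k-1)$-manifold. Suppose that we are given
\begin{enumerate}[(a)]
\item a uniform tubular neighbourhood $\Sigma\times\{w\in\R^{n-k}:|w|<2\delta\}\subset Q$;
\item a compact domain $B$ in a closed hyperbolic $k$-manifold, with a collar $\Sigma\times[r_m,2\delta]_r$ of $\partial B=\{r=2\delta\}$, where $r_m\to0$. On this collar, the hyperbolic metric is the restriction of an end over $\Sigma$, with $y=r$.
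\end{enumerate}
Define
\begin{equation}\label{eq:surgery}
Q'=\big(Q\setminus\{|w|\leq\delta\}\big)\cup\big(\mathring B\times\Ss^{n-k-1}\big),
\end{equation}
where $(\sigma,r\omega)\in Q$ is identified with $((\sigma,r),\omega)$ for $\delta<r<2\delta$ and $|\omega|=1$. Replacing the lower bound $\delta$ by a smaller positive constant does not change $Q'$, up to uniform diffeomorphism. None of these manifolds needs to be connected. If $k=0$, then $\Sigma$ is empty and $B$ is finite. If $k=n$, then $\Ss^{-1}$ is empty and $Q'=Q\setminus\Sigma$.

\begin{proposition}\label{prop:handle}
If $Q$ is reached, so is $Q'$.
\end{proposition}

The gluing is Kosinski's attachment of handles without corners \cite{Kos}. For $k=1$ it is the Maskit-type gluing used in \cite{WZ}.

\begin{proof}
Choose a uniform metric $h_\Sigma$ on $\Sigma$, and a uniform metric $h$ on $Q$ equal to $h_\Sigma+dw^2$ for $|w|\leq\delta$. By Lemma \ref{lemma:interpolation}, we may assume that the end over $Q$ is $y^{-2}(dy^2+h)$ for $y\leq y_1$, where $0<y_1<\delta$. Near $\Sigma$, write $(y,w)=r\omega$, with $\omega$ in the hemisphere $\Ss_+=\{\omega\in\Ss^{n-k}:\omega_0>0\}$. For $r\leq y_1$, the metric becomes
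\begin{equation}\label{eq:polar}
\frac1{\omega_0^2}\Big(\frac{dr^2+h_\Sigma}{r^2}+g_{\Ss}\Big),
\end{equation}
where $g_\Ss$ is the round metric.

Now apply Lemma \ref{lemma:interpolation} in the collar of $B$, with $\tau<y_1/5$ small, and then take $m$ so large that $r_m<\tau^2$. We get a uniform $\epsilon$-pinched metric $g_B$ on $B'=B\setminus\{r\geq3\tau\}$. It equals $r^{-2}(dr^2+h_\Sigma)$ on $\{\tau\leq r<3\tau\}$, and it is the hyperbolic metric outside $\{r\geq\tau^2\}$.

Give $B'\times\Ss_+$ the metric $\omega_0^{-2}(g_B+g_\Ss)$. Since $\omega_0^{-2}g_\Ss$ is the hemisphere model of $\Hh^{n-k}$, this is the warped product $\cosh^2\rho\,g_B+g_{\Hh^{n-k}}$, where $\rho$ is the distance to the pole. By the usual formulas for warped products, its curvature tensor differs from that of constant curvature $-1$ only in the components tangent to $B'$. On planes tangent to $B'$ we have $K+1=(K_B+1)/\cosh^2\rho$. Hence this metric is $\epsilon$-pinched.

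It agrees with \eqref{eq:polar} for $\tau<r<3\tau$. We may therefore remove $\{r\leq\tau\}$ from the given manifold and glue in $B'\times\Ss_+$. The result is the interior of a compact manifold with boundary $Q'$.

To see that it has an end over $Q'$, let $\varrho(r)>0$ be smooth, equal to $r$ for $r\leq3\tau$ and constant for $r\geq4\tau$. Extend it by that constant away from $\Sigma$. The function $y'=y/\varrho$ extends to the handle as $\omega_0$. Near $\{y'=0\}$, the metric multiplied by $y'^2$ is $\varrho^{-2}(dy^2+h)$ on the first piece and $g_B+g_\Ss$ on the second. This metric is uniform, and gives $|dy'|=1$ along $\{y'=0\}$.
\end{proof}

\section{The topology of the closing piece}\label{sec:topology}

We now look for surgeries \eqref{eq:surgery} that lead from $\partial\overline W$ to the empty manifold. The intermediate manifolds will be level sets of a function on a fibre product, whose two factors we construct first.

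\subsection{A Morse function adapted to a cubulation}

\begin{lemma}\label{lemma:morse}
Let $Y$ be a compact $n$-manifold with non-empty boundary. There are smooth maps $F:Y\to[-1,n]$ and $\phi_1,\dots,\phi_\nu:Y\to\R/2\Z$ with the following properties, where $I(q)=\{i:\phi_i(q)=0\}$.
\begin{enumerate}
\item $\partial Y=F^{-1}(-1)$ is a regular level, and all the $\phi_i$ equal $1$ near it.
\item If $q$ is not a critical point of $F$, then $dF$ and the $d\phi_i$, $i\in I(q)$, are linearly independent at $q$.
\item Let $q$ be a critical point, $I=I(q)$ and $k=|I|$. Near $q$, we have $\phi_j=1$ for $j\notin I$, and there are coordinates $((\phi_i)_{i\in I},w)\in\R^k\times\R^{n-k}$ centred at $q$ in which
\[
F=k-\sum_{i\in I}\phi_i^2+|w|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The cubes.} Take a smooth triangulation of $Y$ \cite{Mun}. Attach the cone $\partial Y\times[0,1]_t/\{t=0\}$ along $\{t=1\}$, and call its apex $o$. We obtain a simplicial complex $\hat Y$ that is a smooth manifold away from $o$. Let $b_1,\dots,b_\nu$ be its barycentric coordinates, and put
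\[
\xi_i=2\frac{b_i}{\max_jb_j}-1.
\]
The map $\xi$ identifies $\hat Y$ with a union of $n$-dimensional faces of $[-1,1]^\nu$. Away from $o$, these cubes are smoothly embedded, and the $\xi_i$ are locally Lipschitz. The fields $D_j=(1-\xi_j^2)\partial/\partial\xi_j$ are tangent to every face of $[-1,1]^\nu$. So they define continuous vector fields on $\hat Y\setminus\{o\}$.

Let $c$ be the centre of a $k$-dimensional cube of $\hat Y$, with $0\leq k\leq n$. Then $\xi_i(c)=0$ for $i$ in a set $I=I_c$ of $k$ indices, and $\xi_j(c)=\pm1$ for the others. Put
\[
\rho_c(\xi)=\sum_{j\notin I}(1-\xi_j^2),\qquad E_c=-\sum_{j\notin I}\xi_j(c)D_j.
\]
For $c\neq o$, let $w_c$ be a submersion from a neighbourhood of $c$ to $\R^{n-k}$ that vanishes on the cube. For $c=o$, let $w_o=t$. We claim that near $c$, wherever $\rho_c>0$,
\begin{equation}\label{eq:radial}
|w_c|^2\leq\rho_c,\qquad E_c\rho_c>0,\qquad E_c|w_c|^2>0.
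\end{equation}
Indeed, let $z_j=1-|\xi_j|$ for $j\notin I$, so that $E_cz_j=z_j(2-z_j)$. If $c\neq o$, then on each $n$-cube containing $c$, $|w_c|$ is comparable to $|z|$ and $E_cw_c=2w_c+O(|z|^2)$. If $c=o$, then $\sum z_j=2t/(1-t)$. The claim follows in both cases.

Choose disjoint neighbourhoods $U_c$ of the centres, on which \eqref{eq:radial} holds and $|\xi-\xi(c)|<1/8$. Let $\theta$ be a smooth nonincreasing cutoff, equal to $1$ near $(-\infty,0]$, and put $\theta_c(\xi)=\theta(|\xi_I|^2)\,\theta(\rho_c(\xi))$. We choose $\theta$ so that $\theta_c$ has compact support in $U_c$. Define
\begin{equation}\label{eq:F0}
F^0=\sum_i(1-\xi_i^2)+\sum_c\mathbf 1_{U_c}\,\theta_c(\xi)\big(|w_c|^2-\rho_c(\xi)\big)\geq0.
\end{equation}

Let $q$ be a point that is not a centre. We claim that there is a linear combination $E$ of those $D_j$ for which $\xi_j(q)\neq0$, such that $EF^0(q)\neq0$. If $q\in U_c$ and $\rho_c(q)>0$, take $E=E_c$. By \eqref{eq:radial}, and because $E_c\theta_c\leq0$,
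\[
E_cF^0=(1-\theta_c)E_c\rho_c+\theta_cE_c|w_c|^2+(E_c\theta_c)(|w_c|^2-\rho_c)>0.
\]
In the other cases, the second sum in \eqref{eq:F0} vanishes near $q$ on the open cube containing $q$. We then take $E=D_j$, where $0<|\xi_j(q)|<1$.

\emph{The smoothing.} Remove $\{t<t_0\}$, where $t_0$ is so small that $\theta_o=1$ near $\{t\leq2t_0\}$, and identify what remains with $Y$. Mollify $\xi_i$ at scale $\eta$ in finitely many charts, and patch with a partition of unity. This gives smooth functions $\xi_i^\eta$ with bounded differentials. As $\eta\to0$, we have uniformly
\begin{equation}\label{eq:mollify}
\xi_i^\eta\to\xi_i,\qquad D_j\xi_i^\eta\to\delta_{ij}(1-\xi_i^2).
\end{equation}
For the second limit, note that in a chart, commuting $D_j$ with the mollifier produces an error bounded by the Lipschitz constant of $\xi_i$ times the modulus of continuity of $D_j$ at scale $\eta$.

Define $F$ by replacing $\xi$ with $\xi^\eta$ in \eqref{eq:F0}. Then $F\to F^0$ and $D_jF\to D_jF^0$ uniformly. Set $\phi_i=\zeta(\xi_i^\eta)$ modulo $2$, where $\zeta$ is smooth, odd and nondecreasing, is the identity on $[0,1/4]$, and equals $1$ on $[1/2,\infty)$.

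Consider a centre $c\neq o$, and $I=I_c$. The vectors $D_i(c)$, $i\in I$, form a basis of $\ker dw_c$. By \eqref{eq:mollify}, there is a neighbourhood of $c$ on which, for all small $\eta$, the map $(\xi_I^\eta,w_c)$ is a local diffeomorphism and $F=k-|\xi_I^\eta|^2+|w_c|^2$. There we also have $\phi_i=\xi_i^\eta$ for $i\in I$, and $\phi_j=1$ for $j\notin I$. This gives (2) and (3) on that neighbourhood.

Consider now a point $q$ that is not a centre, and $J=\{i:\xi_i(q)=0\}$. Evaluate the forms $(d\xi_i^\eta)_{i\in J}$, $dF$ on the vectors $(D_i)_{i\in J}$, $E$. The limit matrix at $q$ is triangular and invertible. So on some neighbourhood of $q$ and for all small $\eta$, these forms are independent, and $I(\cdot)\subset J$. By compactness, (2) and (3) hold on $Y$ for small $\eta$.

Finally, $F=t^2$ on $\{t_0\leq t\leq2t_0\}$. Near $t=t_0$, we replace it by a function of $t$ with positive derivative that equals $-1$ at $t_0$. This gives (1), and $F\leq n$ follows from (3).
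\end{proof}

\subsection{Hyperbolic manifolds with distant walls}

The second factor is an arithmetic manifold of the kind used in \cite{CD} and \cite{Ont}. Let $\mathcal O=\Z[\sqrt2]$ and $\Lambda=\mathcal O^{\nu+1}$, with basis $e_0,\dots,e_\nu$ and the form
\[
\langle z,z\rangle=-\sqrt2z_0^2+z_1^2+\dots+z_\nu^2.
\]
We identify $\Hh^\nu$ with one sheet of $\{\langle z,z\rangle=-1\}$. A bar denotes Galois conjugation; the conjugate form is positive definite. From now on $m$ is a multiple of $8$, and $\Gamma_m$ is the group of isometries of $\Lambda$ that are congruent to the identity modulo $m$. A \emph{wall of type $i$}, for $1\leq i\leq\nu$, is a hyperplane $a^\perp\subset\Hh^\nu$ with $a\in\Gamma_me_i$.

\begin{lemma}\label{lemma:walls}
\leavevmode
\begin{enumerate}
\item $\Gamma_m$ preserves $\Hh^\nu$, and $X=\Hh^\nu/\Gamma_m$ is a closed manifold.
\item Two distinct walls are either orthogonal and of different types, or at distance at least $R_m$, where $R_m\to\infty$. The walls of type $i$ project to a closed, embedded, co-oriented hypersurface $H_i\subset X$.
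\item $H_1\cap\dots\cap H_\nu$ is a single point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim is a statement on spinor norms (compare \cite{MR}), for which we give a direct argument. Let $\gamma\in\Gamma_m$, $T=(1+\gamma)/2$ and $\Delta=\det T$. Since $T\equiv1$ modulo $4$, the integer $\Delta\bar\Delta$ is $1$ modulo $4$. The form $\operatorname{Tr}_{\Q(\sqrt2)/\Q}\langle\cdot,\cdot\rangle$ is unimodular on $\Lambda'=\Lambda\otimes\Z[\frac12]$, and the adjoint of $T$ satisfies $T^{-1}+(T^*)^{-1}=2$. Therefore
\[
(z,z')\mapsto\operatorname{Tr}\langle T^{-1}z,z'\rangle\in\Q/\Z[\tfrac12]
\]
is a nondegenerate alternating pairing on the finite group $\Lambda'/T\Lambda'$. The order $|\Delta\bar\Delta|$ of this group is thus an odd square. It is then $1$ modulo $4$, which forces $\Delta\bar\Delta>0$. As $\bar\gamma$ preserves a definite form, $\bar\Delta\geq0$. Hence $\Delta>0$.

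If $\gamma$ exchanged the two sheets, $-\gamma$ would be an isometry of $\Hh^\nu$ without the eigenvalue $1$. It would be loxodromic, with two eigenvalues $e^{\pm\ell}$ and the others of modulus one. This would give $\Delta<0$. So $\Gamma_m$ preserves $\Hh^\nu$. It is discrete and cocompact because the conjugate form is definite \cite{MT}, and torsion free by Minkowski's lemma.

(2) Let $a\in\Gamma_me_i$ and $b\in\Gamma_me_j$. Then $\langle a,b\rangle=\delta_{ij}+m\alpha$ with $\alpha\in\mathcal O$. The Cauchy--Schwarz inequality for the conjugate form gives $|\bar\alpha|\leq2/m$. If $\alpha\neq0$, then $|\alpha\bar\alpha|\geq1$, so $|\langle a,b\rangle|\geq m^2/2-1$. In that case $|\langle a,b\rangle|$ is the hyperbolic cosine of the distance between the walls. If $\alpha=0$ and $i\neq j$, the walls are orthogonal. If $\alpha=0$ and $i=j$, equality holds in Cauchy--Schwarz, and $a=b$. In particular $-a\notin\Gamma_me_i$, so the vectors $a$ co-orient $H_i$.

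(3) A point of the intersection lifts to the common point of walls $a_i^\perp$, with $a_i\in\Gamma_me_i$. By (2), the $a_i$ are orthonormal. As $\mathcal O$ is principal, their orthogonal complement in $\Lambda$ has a generator $a_0$, and $(a_0,\dots,a_\nu)$ is a basis of $\Lambda$. Multiply $a_0$ by a unit so that the matrix $\gamma$ with these columns has determinant $1$. Comparing Gram determinants gives $\langle a_0,a_0\rangle=-\sqrt2$, so $\gamma$ is an isometry. Modulo $m$ and for $i\geq1$, we have $a_i\equiv e_i$, and hence $\langle a_0,e_i\rangle\equiv0$. Together with $\det\gamma=1$, this gives $a_0\equiv e_0$. So $\gamma\in\Gamma_m$, and our point is the image of $e_1^\perp\cap\dots\cap e_\nu^\perp$.
\end{proof}

\subsection{The fibre product}

Apply Lemma \ref{lemma:morse} to $Y=\overline W$. Fix $0<\delta<1/3$ such that the boxes $\{|\phi_I|\leq3\delta,\ |w|\leq3\delta\}$ around the critical points are disjoint and contained in the charts of that lemma.

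Let $\chi$ be a smooth odd function, with $\chi'>0$ on $(-1,1)$ and $\chi=1$ on $[1,\infty)$. Let $\lambda$ be a large constant, to be fixed in Lemma \ref{lemma:core}. Within distance $R_m/2$ of $H_i$, let $u_i$ be the hyperbolic sine of the signed distance to $H_i$. Locally $u_i=\langle\cdot,a\rangle$. So where the walls involved are orthogonal,
\begin{equation}\label{eq:u}
\nabla du_i=u_i\,g_X,\qquad\langle du_i,du_j\rangle=\delta_{ij}+u_iu_j.
\end{equation}
Define smooth maps $v_i:X\to\R/2\Z$ by $v_i=1+\chi(u_i/\lambda)$ where $|u_i|<\lambda$, and $v_i=0$ elsewhere. Set
\[
Z=\{(q,x)\in Y\times X:\ \phi_i(q)=v_i(x)\text{ for all }i\},
\]
and regard $F$ as a function on $Z$.

\begin{lemma}\label{lemma:Z}
The set $Z$ is a compact $n$-manifold of bounded geometry, with boundary $\{F=-1\}=\partial Y\times\{\text{point}\}$. The function $F$ is uniform. Its gradient is bounded below over the complement of any neighbourhood of the critical points in $Y$.
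\end{lemma}

\begin{proof}
Let $(q,x)\in Z$. For $i\in I(q)$ we have $dv_i=0$ at $x$, and the corresponding $d\phi_i$ are independent by Lemma \ref{lemma:morse}. For $j\notin I(q)$ we have $|u_j(x)|<\lambda$, and the corresponding $dv_j$ are independent by \eqref{eq:u}. So the $\nu$ equations are independent, and the tangent space of $Z$ projects onto $\bigcap_{i\in I(q)}\ker d\phi_i$. By Lemma \ref{lemma:morse}(2), $dF\neq0$ on $Z$ unless $q$ is critical. By Lemmas \ref{lemma:morse}(1) and \ref{lemma:walls}(3), $Z$ coincides with $Y\times\{\text{point}\}$ over a neighbourhood of $\partial Y$.

The manifolds $X$ all cover $\Hh^\nu/\Gamma_8$, so they have bounded geometry. Lift the $v_i$ to a unit ball of $\Hh^\nu$. By Lemma \ref{lemma:walls}(2), for large $m$ an isometry brings the centre of the ball into a fixed compact set, and each $v_i$ to either $0$ or $1+\chi(z_i/\lambda)$. Thus $Z$ and $F$ are described by finitely many compact local models that do not depend on $m$. The bounds follow.
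\end{proof}

Let us describe $Z$ above the box around a critical point, with $I$ and $k$ as in Lemma \ref{lemma:morse}(3). The equations $v_j=1$, $j\notin I$, define the closed hyperbolic $k$-manifold $H=\bigcap_{j\notin I}H_j$. The other equations determine $\phi_I$. So this part of $Z$ is
\begin{equation}\label{eq:box}
\{(x,w)\in H\times\R^{n-k}:\ \beta(x)\leq9\delta^2,\ |w|\leq3\delta\},\qquad F=k-\beta+|w|^2.
\end{equation}
Here
\[
\beta=\sum_{i\in I}\psi(|u_i|/\lambda),\qquad\psi=(1-\chi)^2,
\]
each term being zero far from $H_i$.

\begin{lemma}\label{lemma:core}
For $\lambda$ large enough, $B=\{\beta\leq4\delta^2\}\subset H$ and $\Sigma=\{\beta=\delta^2\}$ satisfy assumption (b) of Proposition \ref{prop:handle}. The collar coordinates extend uniformly to $r\leq3\delta$, and $r=\sqrt\beta$ for $\delta\leq r\leq3\delta$.
\end{lemma}

\begin{proof}
There is nothing to prove if $k=0$. Otherwise, the walls of type $i\in I$ near a point of $H$ are orthogonal to $H$, so \eqref{eq:u} holds on $H$.

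\emph{Convexity.} Consider a point where $\delta^2\leq\beta\leq9\delta^2$, and keep only the indices $i\in I$ with $|u_i|<\lambda$. Changing signs, we may assume that these $u_i$ are positive. Put $s_i=u_i/\lambda$, $\alpha_i=du_i/u_i$ and $a_i=-s_i\psi'(s_i)>0$. Since $\beta\leq9\delta^2<1$, we have $s_i\geq s_0>0$. Since $\beta\geq\delta^2$, we have $a:=\sum a_i\geq a_0>0$. The constants $s_0$ and $a_0$ do not depend on $\lambda$. By \eqref{eq:u},
\[
d\beta=-\sum a_i\alpha_i,\qquad\nabla d\beta=-a\,g_H+\sum s_i^2\psi''(s_i)\,\alpha_i\otimes\alpha_i.
\]
Moreover $\langle\alpha_i,\alpha_j\rangle\geq1$, and $|\alpha_i-\alpha_j|\leq2/(s_0\lambda)$. The first inequality gives $|d\beta|\geq a_0$. If $e$ is a unit vector in $\ker d\beta$, a convex combination of the $\alpha_i(e)$ vanishes, so the second inequality gives $|\alpha_i(e)|\leq2/(s_0\lambda)$. Hence $\nabla d\beta(e,e)\leq-a_0+C\lambda^{-2}$. We fix $\lambda$ so that this is negative for every critical point. Then $\Omega=\{\beta\geq\delta^2\}$ has strictly convex boundary $\Sigma$.

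\emph{Width of the collar.} Work in the universal cover $\Hh^k$ of a component of $H$. The components of the preimage $\widetilde\Omega$ are closed, connected and locally convex, so they are convex. The walls lie in $\widetilde\Omega$, because $\beta\geq1$ on them.

Every point of $\widetilde\Omega$ is within distance $\operatorname{arsinh}\lambda$ of a wall. Along the perpendicular from the point to this wall, the distance to each wall orthogonal to it does not increase. So $\beta$ stays at least equal to its initial value, and the perpendicular lies in $\widetilde\Omega$. Suppose now that two points of $\widetilde\Omega$ are at distance less than $R_m-2\operatorname{arsinh}\lambda$. Their walls are equal or orthogonal, so they meet in $\Hh^k$, and the two points lie in the same component.

The components are therefore convex sets whose mutual distances tend to infinity with $m$. It follows that the outward normal exponential map embeds $\Sigma\times[0,L_m]_s$ in $\{\beta\leq\delta^2\}$, with $L_m\to\infty$. If $A>0$ is the shape operator of $\Sigma$, the metric there is
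\[
ds^2+g_\Sigma\big((\cosh s+\sinh s\,A)^2\,\cdot\,,\cdot\big).
\]
In the variable $r=\frac\delta2e^{-s}$, it equals $r^{-2}(dr^2+h_r)$, where
\[
h_r=g_\Sigma\Big(\big(\tfrac\delta4(1+A)+\tfrac{r^2}\delta(1-A)\big)^2\,\cdot\,,\cdot\Big).
\]
This formula defines an end over $\Sigma$.

\emph{The coordinate $r$.} Choose $s_*>0$ such that $\partial_s\beta\leq-a_0/2$ and $\sqrt\beta\geq\delta/2$ for $0\leq s\leq s_*$. Let $\theta(s)$ be nonincreasing, equal to $1$ near $0$ and to $0$ for $s\geq s_*$. Redefine
\[
r=\theta\sqrt\beta+(1-\theta)\tfrac\delta2e^{-s}\quad\text{for }0\leq s\leq L_m,
\]
and put $r=\sqrt\beta$ on $\{\delta^2\leq\beta\leq9\delta^2\}$. On $[0,s_*]$, the derivative $\partial_sr$ is negative and bounded away from $0$. The gradient lines of $r$ through $\Sigma$ give the collar coordinates $(\sigma,r)$. For $s\geq s_*$, these lines are the normal geodesics, relabelled by a uniform diffeomorphism of $\Sigma$. So the metric is still the restriction of an end.
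\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
The level $\{F=-1\}$ of $Z$ is $\partial\overline W$, so it is reached. The critical values of $F$ belong to $\{0,\dots,n\}$. By Lemma \ref{lemma:Z}, two regular levels with no critical value between them are uniformly diffeomorphic. We will show that if $Q^-=\{F=k-\delta^2\}$ is reached, so is $Q^+=\{F=k+\delta^2\}$. This is enough, since $\{F=n+\delta^2\}$ is empty.

The argument is the usual passage through a critical level \cite{Mil}. We treat all the critical points of value $k$ together, taking for $H$, $B$ and $\Sigma$ the disjoint unions of the corresponding manifolds. In \eqref{eq:box}, $Q^-$ is given by $\beta=\delta^2+|w|^2$. So the coordinates $(\sigma,w)$ define a uniform tubular neighbourhood $\Sigma\times\{|w|<2\delta\}\subset Q^-$. Likewise, $Q^+$ is given by $|w|^2=\delta^2+\beta$. So $(x,w/|w|)$ identifies $Q^+\cap\{\beta<4\delta^2\}$ with $\mathring B\times\Ss^{n-k-1}$.

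Remove from $\{|F-k|\leq\delta^2\}$ the points of \eqref{eq:box} where $\beta|w|^2<2\delta^4$. At the remaining points of \eqref{eq:box} we have $\beta\geq\delta^2$, so that $\beta=r^2$. In particular, the gradient of $F$ is bounded below on the remaining set. Its subset $\{\beta|w|^2\leq20\delta^4\}$ lies in $\{\beta\leq5\delta^2,\ |w|^2\leq5\delta^2\}$, well inside \eqref{eq:box}. Take the vector field $-r\partial_r+w\cdot\partial_w$ on this subset, patch it with $\nabla F$ elsewhere, and normalise it so that $F$ increases at unit speed.

On the subset, the flow preserves $\sigma$, $w/|w|$ and $\beta|w|^2$. It thus defines a uniform diffeomorphism
\[
Q^-\setminus\{|w|\leq\delta\}\longrightarrow Q^+\setminus\{\beta\leq\delta^2\}.
\]
For $\delta<\varrho<2\delta$, a point of $Q^-$ with $|w|=\varrho$ has $\beta|w|^2=\varrho^2(\varrho^2+\delta^2)$, so its image has $r=\varrho$. This is the identification in \eqref{eq:surgery}. Hence $Q^+$ is uniformly diffeomorphic to $(Q^-)'$, which is reached by Lemma \ref{lemma:core} and Proposition \ref{prop:handle}.

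Note the order of the choices. The constant $\delta$ depends only on $Y$, $F$ and the $\phi_i$. Then comes $\lambda$, then the parameters of the $n+1$ successive applications of Proposition \ref{prop:handle}. The integer $m$ is chosen last.
\end{proof}

\section{The geodesic flow of the closed manifold}\label{sec:flow}

Let $V$ be a normal field of class $H^1$ along a geodesic segment $c$, vanishing at the endpoints. Its index form is
\[
\Ind(V)=\int|V'|^2-\langle R(V,\dot c)\dot c,V\rangle\,ds.
\]
It is positive definite if and only if the segment has no conjugate points. We write $\|V\|$ for the $L^2$ norm. If $J$ is a normal Jacobi field and $\theta$ is a function such that $\theta J$ vanishes at the endpoints, an integration by parts gives
\begin{equation}\label{eq:cutoff}
\Ind(\theta J)=\int\theta'^2|J|^2\,ds.
\end{equation}

The first lemma is a version of an argument of Klingenberg \cite{Kli}.

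\begin{lemma}\label{lemma:infinity}
Let $c$ be a geodesic without conjugate points, defined on $[-\eta,\infty)$ with $\eta>0$. A Jacobi field $J$ that vanishes at $0$ and is bounded on $[0,\infty)$ is zero.
\end{lemma}

\begin{proof}
The tangential part of $J$ is linear and bounded, so $J$ is normal. Let $\theta$ be compactly supported and equal to $1$ near $0$. Put $V_T=\theta(s/T)J$ for $s\geq0$, and $V_T=0$ for $s\leq0$. By \eqref{eq:cutoff}, $\Ind(V_T)=O(1/T)$. If $U$ is a normal field supported near $0$, then $\Ind(V_T,U)=-\langle J'(0),U(0)\rangle$ for large $T$. The Cauchy--Schwarz inequality for $\Ind$ gives $J'(0)=0$.
\end{proof}

\begin{lemma}\label{lemma:gap}
If $M$ satisfies (iii), there is $\mu>0$ such that $\Ind(V)\geq\mu\|V\|^2$ on every geodesic segment of $M$.
\end{lemma}

\begin{proof}
Otherwise there are segments whose first Dirichlet eigenvalues $\mu_j>0$ tend to $0$. Their lengths are bounded below, because the curvature is bounded. Take eigenfields $V_j$, so that $V_j''+R(V_j,\dot c_j)\dot c_j=-\mu_jV_j$. Normalise them, and shift the time, so that $\max|V_j|=|V_j(0)|=1$. Then $V_j''$ is bounded, and hence so is $V_j'$.

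A subsequence converges to a nonzero normal Jacobi field $J$, with $J$ and $J'$ bounded, along a geodesic of $M$ defined on a closed interval. The field $J$ vanishes at the finite endpoints of this interval. If there are two of them, they are conjugate. If there is one, we have a conjugate point at infinity. If there is none, $(J,J')$ is a bounded orbit of the linearised flow over the trapped set, transverse to the flow direction. This contradicts hyperbolicity.
\end{proof}

Assume now that $n=2$ or $\II_{\partial M}\geq0$, and let $0<\epsilon\leq1/2$. For large $\kappa$, apply Theorem \ref{thm:closing} to $(\hat M,\kappa^2g_\kappa)$ with $W_0=M_1$, and scale back. We obtain a closed connected manifold $N_\kappa$ containing $(M_1,g_\kappa)$. By Lemma \ref{lemma:collar}, its curvature is within $\epsilon\kappa^2$ of $-\kappa^2$ outside $M_{1/\kappa}$. Extend $P$ to $N_\kappa$ by the constant $\kappa^2/2$. Then
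\begin{equation}\label{eq:K}
K\leq C-P\quad\text{on }N_\kappa,
\end{equation}
with $C$ independent of $\kappa$.

\begin{lemma}\label{lemma:limit}
Let $a<b$, and let $c_\kappa:[a,b]\to N_\kappa$ be geodesics, with $\kappa\to\infty$ and $\int P(c_\kappa)\,ds$ bounded. Then a subsequence converges in $C^1$ to a geodesic of $M$. Along this subsequence, $f(c_\kappa)\to1$ uniformly, and the parallel transports converge to the parallel transport of $g$.
\end{lemma}

\begin{proof}
The time spent outside $M_{1/\kappa}$ is $O(\kappa^{-2})$, so $c_\kappa$ stays in $M_{2/\kappa}$ for large $\kappa$. Along $c_\kappa$, the function $p$ is bounded in $L^2$. We have $0\leq\log f\leq2p/\kappa$, and the derivative $p\dot t$ of $\log f$ is bounded in $L^2$. Hence $f\to1$ uniformly.

The connections of $g_\kappa$ and $\hat g$ differ by a tensor of size $O(p+f^2-1)$. Let $\dot c^\top$ be the component of the velocity tangent to the slices. In terms of $\hat g$, the geodesic equation of $g_\kappa$ reads
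\[
\hat\nabla_{\dot c}\dot c=p\,\big(f^2|\dot c^\top|^2\partial_t-2\dot t\,\dot c^\top\big)+(f^2-1)\II(\dot c^\top,\dot c^\top)\partial_t.
\]
So the $c_\kappa$ are bounded in $H^2$. After extraction, they converge weakly in $H^2$ and strongly in $C^1$ to a unit speed curve $c$ in $M$, and $p(c_\kappa)$ converges weakly in $L^2$ to some $\bar p\geq0$. The function $\bar p$ vanishes where $c$ is in the interior of $M$, and
\[
\hat\nabla_{\dot c}\dot c=\bar p\,\big(|\dot c^\top|^2\partial_t-2\dot t\,\dot c^\top\big).
\]

If $n=2$, then $\bar p=0$ by \eqref{eq:dim2}. In the convex case, we use that $t\circ c$ is of class $H^2$ near its zero set. At almost every point of that set we have $\dot t=\ddot t=0$, so
\[
0=\ddot t=\II(\dot c,\dot c)+\bar p.
\]
Again $\bar p=0$. Thus $c$ is a geodesic, and $\int p(c_\kappa)\,ds\to0$. The difference of the connections tends to $0$ in $L^1$ along $c_\kappa$, which gives the last claim.
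\end{proof}

\begin{lemma}\label{lemma:local}
Assume (iii), let $\mu$ be given by Lemma \ref{lemma:gap}, and let $L>0$. For large $\kappa$, we have $\Ind(V)\geq\frac\mu2\|V\|^2$ on every geodesic segment of length $L$ in $N_\kappa$.
\end{lemma}

\begin{proof}
Suppose that, along a sequence $\kappa\to\infty$, there are geodesics $c_\kappa:[0,L]\to N_\kappa$ and fields $V_\kappa$ with $\|V_\kappa\|=1$ and $\Ind(V_\kappa)<\mu/2$. By \eqref{eq:K},
\[
\int|V_\kappa'|^2+P(c_\kappa)|V_\kappa|^2\,ds\leq C.
\]
Read the $V_\kappa$ in parallel orthonormal frames. After extraction, they converge uniformly, and weakly in $H_0^1([0,L],\R^{n-1})$, to some $V$ with $\|V\|=1$.

On each compact interval contained in $\{V\neq0\}$, the integral of $P(c_\kappa)$ is bounded. Apply Lemma \ref{lemma:limit} and extract diagonally. On each component $(a_j,b_j)$ of $\{V\neq0\}$, the curves and their frames converge to a geodesic of $M$ with a parallel frame. This geodesic extends to $[a_j,b_j]$, and $V$ defines along it a normal field $V^j$ that vanishes at both endpoints.

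The functions $\langle R(V_\kappa,\dot c_\kappa)\dot c_\kappa,V_\kappa\rangle$ are bounded above by $C|V_\kappa|^2$. So their upper limit is at most $0$ where $V=0$. On $(a_j,b_j)$, it is at most $\langle R(V^j,\dot c)\dot c,V^j\rangle$, by Lemma \ref{lemma:collar}. Fatou's lemma and the weak lower semicontinuity of $\int|V'|^2$ give
\[
\frac\mu2\geq\liminf\Ind(V_\kappa)\geq\sum_j\Ind(V^j)\geq\mu\sum_j\|V^j\|^2=\mu,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Klingenberg's theorem, (i) implies (ii). By Lemma \ref{lemma:infinity}, (ii) implies (iii).

Assume (iii). Choose $L$ with $\pi^2/L^2\leq\mu/4$, and then $\kappa$ as in Lemma \ref{lemma:local}. Let $\theta(s)=\sqrt{2/L}\,\sin(\pi s/L)$ on $[0,L]$, extended by zero, and $\theta_a=\theta(\cdot-a)$. Let $V$ be a compactly supported normal field along a complete geodesic of $N_\kappa$. Expanding the derivative of $\theta_aV$, we find
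\[
\Ind(V)+\frac{\pi^2}{L^2}\|V\|^2=\int_\R\Ind(\theta_aV)\,da\geq\frac\mu2\|V\|^2.
\]
So $\Ind(V)\geq\frac\mu4\|V\|^2$, and $N_\kappa$ has no conjugate points.

Let $J$ be a normal Jacobi field that is bounded on $\R$. Let $V_T$ be $J$ multiplied by a cutoff that equals $1$ on $[-T,T]$, is supported in $[-2T,2T]$, and has derivative $O(1/T)$. By \eqref{eq:cutoff}, $\frac\mu4\|V_T\|^2\leq\Ind(V_T)=O(1/T)$, so $J=0$. Eberlein's criterion \cite{Ebe} states that a closed manifold without conjugate points is Anosov if no nonzero normal Jacobi field is bounded on $\R$. Hence $N=N_\kappa$ satisfies (i), and it has the announced curvature.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:negative}]
If $M$ is negatively curved, Lemma \ref{lemma:collar} shows that $g_\kappa$ is negatively curved on $M_{1/\kappa}$ for large $\kappa$. So $N_\kappa$ is negatively curved. A non-compact convex co-compact hyperbolic manifold is asymptotically hyperbolic, so the second claim is a case of Theorem \ref{thm:closing}.
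\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{A conjugate point at infinity}

\begin{proof}[Proof of Theorem \ref{thm:examples}(1)]
Consider the quotient of $\Hh^n$ by a pure translation, with its metric
\[
g=d\rho^2+\cosh^2\rho\,dz^2+\sinh^2\rho\,g_{\Ss^{n-2}}.
\]
The function $\cosh\rho$ is convex, strictly so where $\rho>0$. The quantity $\cosh^2\rho\,\dot z$ is constant along geodesics. Let $\gamma$ be a geodesic asymptotic to the core $\{\rho=0\}$, with $\cosh^2\rho\,\dot z=1$ and $\dot\rho=-\tanh\rho$. As $R\to\infty$, the principal curvatures of $\{\rho=R\}$ tend to $1$, and its angle with $\gamma$ tends to $\pi/2$. So a $C^2$ small perturbation of a large tube is a strictly convex domain $M\simeq\Ss^1\times D^{n-1}$, which $\gamma$ enters \emph{orthogonally} at time $0$.

We now add curvature along $\gamma([1,2])$. Take a smooth function $a\geq0$ that is positive exactly on $(1,2)$, and consider the solution of $J''+(a-1)J=0$ equal to $e^{-t}$ for $t\geq2$. It is positive on $[0,2]$ if $a$ is multiplied by a small constant, and it has a zero there if $a$ is multiplied by a large one. At the first constant for which a zero appears, the only zero is at $0$. We keep this multiple of $a$, and rescale $J$ so that
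\[
J(0)=0,\quad J'(0)=1,\quad J>0\text{ on }(0,\infty),\quad J'=-J\text{ on }[2,\infty).
\]
Cutting off $\sqrt{1+|x|^2}-1$ at a large scale gives a compactly supported function $\Psi$ on $\R^{n-1}$, equal to $|x|^2/2+O(|x|^4)$ near $0$, such that
\[
\operatorname{Hess}\Psi\leq(1-\omega)\,\mathrm{Id},\qquad\omega(x)=\tfrac14\min(|x|^2,1).
\]
In Fermi coordinates $(t,x)$ along $\gamma$, set
\[
g^\eta=e^{2\varphi}g,\qquad\varphi=-\eta^2a(t)\Psi(x/\eta).
\]

As $\eta\to0$, these metrics are bounded in $C^2$ and tend to $g$ in $C^1$. For small $\eta$, the function $\cosh\rho$ is therefore still strictly convex where $\rho>0$. So only the core is trapped, and the trapped set is hyperbolic. For the same reason there is $L>3$, independent of $\eta$, such that a maximal geodesic of $M$ can meet $\operatorname{supp}\varphi$ only within time $L$ of one of its endpoints. The curve $\gamma$ is still a geodesic, and the planes containing $\dot\gamma$ have curvature $a-1$. Hence $J$, multiplied by a parallel normal field, gives a conjugate point at infinity.

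It remains to exclude conjugate points. Let $c$ be a maximal geodesic with an endpoint at $s=0$, and let $\bar K(s)$ be the largest curvature of a plane containing $\dot c(s)$. Let $y$ solve $y''+\bar Ky=0$, with $y(0)=0$ and $y'(0)=1$. By comparison of index forms, $c$ has no conjugate points if $y$ has no other zero.

\emph{Claim. If $\dot c(0)$ is close enough to $\dot\gamma(0)$ and $\eta$ is small enough, then $y>0$ on $(0,3]$ and $y'(3)\geq-y(3)$.}

Write $c=(t(s),x(s))$ and $d=|x(0)|+|\dot x(0)|$. The constants below do not depend on $\eta$. The metric coefficients are $\delta_{ij}+O(|x|^2)$ and the Christoffel symbols are $O(|x|)$, so $|\ddot x|\leq C|x|$. Thus $|x|+|\dot x|$ is comparable to $d$ on $[0,3]$, and $|x|\geq d/C$ on some subinterval of $[5/4,7/4]$ of length $1/C$. Since $\gamma$ is orthogonal to $\partial M$, we have $t(0)=O(d^2)$, and so $t(s)=s+O(d^2)$.

Along $c$, the functions $\varphi,\varphi_t,\varphi_{tt}$ are $O(d^2)$, and $\varphi_x,\varphi_{tx}$ are $O(d)$. The formula for a conformal change of metric gives
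\[
\bar K(s)\leq K_*(s):=-1+a(s)\big(1-\omega(x(s)/\eta)\big)+Cd^2.
\]
By Sturm's comparison theorem, it suffices to prove the claim for the solution $y_*$ associated with $K_*$. Since $-1\leq K_*\leq a-1+Cd^2$, the same theorem gives $J/2\leq y_*\leq\sinh$ on $[0,3]$ for small $d$. Finally, integrating the derivative of the Wronskian,
\[
J(3)\,(y_*'+y_*)(3)=\int_0^3\big(a\,\omega(x/\eta)-Cd^2\big)y_*J\,ds\geq\frac1C\min\Big(\frac{d^2}{\eta^2},1\Big)-Cd^2.
\]
This is nonnegative when $d$ and $\eta$ are small, which proves the claim.

Suppose now that, along a sequence $\eta\to0$, some maximal geodesics $c_\eta$ have conjugate points. They meet $\operatorname{supp}\varphi$, so they have one or two endpoints. After extraction, the number of endpoints is constant, and the inward velocity at each endpoint converges. We call an endpoint \emph{special} if the limit is $\dot\gamma(0)$.

If we start from an endpoint that is not special, the limit geodesic is nowhere tangent to $\gamma([1,2])$. On bounded intervals, the time spent in $\operatorname{supp}\varphi$ then tends to $0$, and $y\to\sinh$ in $C^1$. So the lengths $\ell$ cannot stay bounded. Nor can they if an endpoint is special. We may thus assume that $\ell>2L$.

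From any endpoint we now have $y>0$ on $(0,L]$ and $y'(L)\geq-y(L)$. If the endpoint is not special, we even have $y'(L)>y(L)$. Both inequalities persist as long as the curvature is $-1$. If there is a single endpoint, $y$ therefore stays positive, a contradiction.

If there are two endpoints, they cannot both be special: the quantity $\cosh^2\rho\,\dot z$ is constant on $[L,\ell-L]$, and it would be close to both $1$ and $-1$. Start from an endpoint that is not special. Then $y'>y>0$ at time $\ell-L$. The solution $\tilde y$ issued from the other endpoint is positive on $[\ell-L,\ell)$, and satisfies $\tilde y'\leq\tilde y$ at time $\ell-L$. The Wronskian $y'\tilde y-y\tilde y'$ is thus a positive constant, and $y>0$ on $[\ell-L,\ell]$. This is again a contradiction.
\end{proof}

\subsection{A 2-convex ball}

\begin{proof}[Proof of Theorem \ref{thm:examples}(2)]
Let $S$ be $\R^2$ with the metric $dr^2+a(r)^2d\vartheta^2$, where $a'>0$, $a=r$ near $0$, and $a'=1/4$ for $r\geq1$. The region $\{r\geq1\}$ is part of a flat cone of angle $\pi/2$. So for large $R$ there is a geodesic loop in $\{2<r<R\}$. Let $b(r)$ be smooth, equal to $r^2$ near $0$, positive on $(0,2)$, and zero for $r\geq2$. On $S\times\R^{n-2}_z$, consider the metric
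\[
dz^2+g_z,\qquad g_z=e^{2|z|^2}\big(e^{2z_1b}dr^2+e^{-2z_1b}a^2d\vartheta^2\big).
\]
It is smooth at $r=0$, because the endomorphism given by $\operatorname{diag}(r^2,-r^2)$ in the polar frame is polynomial in Cartesian coordinates. For $r\geq2$, it is a warped product of nonpositive curvature, in which $\{z=0\}$ is totally geodesic. So the loop remains a geodesic.

Let $\psi(r)$ be smooth, zero for $r\leq R$, and with $\psi''>0$ for $r>R$. Put
\[
D=\{z=0,\ \psi\leq1\},\qquad M=\{|z|^2+\eta^2\psi\leq\eta^2\}.
\]
Then $M$ is a ball, and it shrinks to $D$ as $\eta\to0$. It contains a contractible geodesic loop. There is no such loop in a complete manifold without conjugate points, since its exponential maps are coverings. So (i) fails.

A geodesic contained in $D$ is a geodesic of $S$ on which the second fundamental form $b\,(dr^2-a^2d\vartheta^2)$ vanishes. In $\{0<r<2\}$, this would force $\dot r^2=a^2\dot\vartheta^2=1/2$, which is impossible because $a^2\dot\vartheta$ is constant and $a'>0$. So these geodesics stay in $\{r\geq2\}$. They have bounded length and no conjugate points. By compactness, the same is true of all the geodesics contained in a small neighbourhood of $D$. For small $\eta$, (ii) therefore holds, and the trapped set is empty.

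For $r\leq R$, the principal curvatures of $\partial M$ are $2\eta\pm bz_1/\eta$, and $1/\eta$ with multiplicity $n-3$. Since $|z_1|\leq\eta$, any two of them have positive sum when $\eta$ is small. For $r\geq R$, the Hessian of the defining function is
\[
2\,dz^2+4|z|^2g_z+\eta^2\nabla^Sd\psi-\eta^2\big(d|z|^2\otimes d\psi+d\psi\otimes d|z|^2\big).
\]
For small $\eta$, the last term is dominated by half of the first two. The third term is nonnegative, and it is positive definite on $TS$ at the points of $\partial M$ where $z=0$. So this part of $\partial M$ is strictly convex.
\end{proof}

\begin{thebibliography}{AMB92}

\bibitem[AMB92]{AMB}
S.~Aubry, R.~S. MacKay and C.~Baesens.
\newblock Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models.
\newblock {\em Physica D}, 56:123--134, 1992.

\bibitem[CD95]{CD}
R.~Charney and M.~Davis.
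\newblock Strict hyperbolization.
\newblock {\em Topology}, 34:329--350, 1995.

\bibitem[CEG23]{CEG}
D.~Chen, A.~Erchenko and A.~Gogolev.
\newblock Riemannian Anosov extension and applications, 2023.
\newblock arXiv:2009.13665.

\bibitem[Ebe73]{Ebe}
P.~Eberlein.
\newblock When is a geodesic flow of Anosov type? I.
\newblock {\em J. Differential Geom.}, 8:437--463, 1973.

\bibitem[FJ89]{FJ}
F.~T. Farrell and L.~E. Jones.
\newblock Negatively curved manifolds with exotic smooth structures.
\newblock {\em J. Amer. Math. Soc.}, 2:899--908, 1989.

\bibitem[GB23]{GB}
Y.~Guedes Bonthonneau.
\newblock Extending a result of Chen, Erchenko and Gogolev, 2023.
\newblock arXiv:2309.11302.

\bibitem[Gui17]{Gui}
C.~Guillarmou.
\newblock Lens rigidity for manifolds with hyperbolic trapped sets.
\newblock {\em J. Amer. Math. Soc.}, 30:561--599, 2017. arXiv:1412.1760.

\bibitem[Kli74]{Kli}
W.~Klingenberg.
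\newblock Riemannian manifolds with geodesic flow of Anosov type.
\newblock {\em Ann. of Math.}, 99:1--13, 1974.

\bibitem[Kos93]{Kos}
A.~Kosinski.
\newblock {\em Differential manifolds}.
\newblock Academic Press, 1993.

\bibitem[Mil65]{Mil}
J.~Milnor.
\newblock {\em Lectures on the $h$-cobordism theorem}.
\newblock Princeton University Press, 1965.

\bibitem[MR81]{MR}
J.~Millson and M.~S. Raghunathan.
\newblock Geometric construction of cohomology for arithmetic groups I.
\newblock {\em Proc. Indian Acad. Sci. Math. Sci.}, 90:103--123, 1981.

\bibitem[MT62]{MT}
G.~D. Mostow and T.~Tamagawa.
\newblock On the compactness of arithmetically defined homogeneous spaces.
\newblock {\em Ann. of Math.}, 76:446--463, 1962.

\bibitem[Mun66]{Mun}
J.~Munkres.
\newblock {\em Elementary differential topology}.
\newblock Princeton University Press, revised edition, 1966.

\bibitem[NP12]{NP}
T.~T. Nguyen Phan.
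\newblock Nonpositively curved manifolds containing a prescribed nonpositively curved hypersurface, 2012.
\newblock arXiv:1206.0098.

\bibitem[Ont20]{Ont}
P.~Ontaneda.
\newblock Riemannian hyperbolization.
\newblock {\em Publ. Math. IH\'ES}, 131:1--72, 2020. See also arXiv:1110.6374.

\bibitem[WZ26]{WZ}
W.~Wang and J.~Zhu.
\newblock The metric extension problem under positive and negative curvature conditions, 2026.
\newblock arXiv:2609.21518.

\end{thebibliography}
\end{document}
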